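\documentclass[oneside,11pt]{amsart}
\usepackage[margin=2.99cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}\setlist{nosep}
\usepackage[breaklinks,unicode]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title[Recognizing Kleinian surface groups]{Recognizing Kleinian surface groups among convergence actions on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a purely loxodromic convergence action of a closed surface group on the $2$-sphere is topologically conjugate to a Kleinian group if and only if it has a Cannon--Thurston map. The main step needs no such map: every action of this kind has at most two ending laminations, each minimal and filling. This extends a theorem of Thurston and Bonahon from M\"obius transformations to homeomorphisms. When the domain of discontinuity has an invariant component, we deduce that the action is always semiconjugate to a Kleinian group by a cell-like map.
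\end{abstract}

\maketitle

\section{Introduction}

A group of homeomorphisms of a compactum $M$ is a \emph{convergence group} if it acts properly discontinuously on the distinct triples of $M$. The action is \emph{purely loxodromic} if every nontrivial element has north--south dynamics. We call an action on $S^2$ \emph{Kleinian} if some homeomorphism conjugates it to a discrete group of M\"obius transformations, which are allowed to reverse orientation.

Ding and Zalloum \cite{DZ} proved that every convergence action on a perfect compactum is the boundary action of a proper isometric action on a Gromov hyperbolic space $X$. They record the following question, which was raised by Kathryn Mann.

\begin{question}[{\cite[Question 1.4]{DZ}}]\label{q:mann}
For which minimal convergence actions of a hyperbolic group $G$ on $M$ is there a \emph{Cannon--Thurston map}, that is, a continuous equivariant extension $\partial G\to M$ of an orbit map $G\to X$?
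\end{question}

The motivating example in \cite{DZ} is the fiber group of a closed hyperbolic $3$-manifold, acting on $S^2$. We answer Question \ref{q:mann} for all purely loxodromic actions of such groups on the sphere, minimal or not. Throughout the paper, $S=\HH/G$ is a closed orientable hyperbolic surface.

\begin{theorem}\label{thm:main}
A purely loxodromic convergence action of $G=\pi_1(S)$ on $S^2$ has a Cannon--Thurston map if and only if it is Kleinian.
\end{theorem}

In other words, a Cannon--Thurston map exists exactly when $X$ can be taken to be $\mathbb{H}^3$. That Kleinian surface groups have Cannon--Thurston maps is a theorem of Mj \cite{Mj1}. Theorem \ref{thm:main} supplies the converse, and so characterizes these groups, including the degenerate ones, by their topological dynamics.

To find the Kleinian group we have to find its ending laminations, with no $3$-manifold at hand. This turns out to be possible without a Cannon--Thurston map. Call a geodesic of $\HH$ \emph{pinched} if the orbit map sends its two ends to the same point of $S^2$. Call a nonzero geodesic current \emph{ending} if almost every geodesic is pinched, and let $\cL$ be the union of the supports of the ending currents. We identify a lamination with the set of lifts of its leaves to $\HH$.

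\begin{theorem}\label{thm:lam}
For every purely loxodromic convergence action of $G$ on $S^2$, one of the following holds.
\begin{enumerate}
\item $\cL$ is empty, and the orbit map $G\to X$ is a quasi-isometric embedding.
\item $\cL$ is a minimal filling geodesic lamination of $S$.
\item $\cL$ is the union of two distinct minimal filling geodesic laminations of $S_0$, where $S_0$ is either $S$ or a double cover of $S$ whose deck transformation exchanges them.
\end{enumerate}
\end{theorem}

For Kleinian actions this is due to Thurston and Bonahon \cite{Thu,Bon}. It is special to the sphere: Minsky and Wang \cite{MW}, who study ending currents for general proper actions on hyperbolic spaces, exhibit surface group actions with uncountably many ending laminations.

Write $\Lambda$ for the limit set and $\Omega=S^2\setminus\Lambda$. If $\Omega$ has an invariant component, Theorem \ref{thm:lam} produces a Kleinian model with no further hypothesis.

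\begin{theorem}\label{thm:domain}
Suppose that a purely loxodromic convergence action of $G$ on $S^2$ preserves a component $\Omega_0$ of $\Omega$. There are a discrete faithful representation $\rho\colon G\to\mathrm{PSL}_2(\mathbb{C})$ and a continuous equivariant surjection $\Phi\colon S^2\to\Chat$ whose fibers are non-separating continua. The fibers over $\Phi(\Omega_0)$ and over the conical limit points of $\rho(G)$ are points. Moreover, the action is Kleinian if and only if $\Lambda$ is locally connected.
\end{theorem}

Martin and Skora \cite{MS} conjectured that every convergence group on $S^2$ is covered by a Kleinian group, meaning that it is the image of one under an equivariant cell-like map. Earlier work includes that of Martin and Tukia on groups with an invariant pair of components \cite{MT}, and that of Hruska and Walsh on geometrically finite groups \cite{HW}. The uniform case is Cannon's conjecture, for which a proof was recently given in \cite{OAI}; we do not use it. The content of our theorems lies in the geometrically infinite case. Parabolic elements have to be excluded from Theorem \ref{thm:main}, since parabolic subgroups of convergence groups on $S^2$ need not be virtually abelian.

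We do not settle the Martin--Skora conjecture for purely loxodromic surface groups; note that the map $\Phi$ points in the direction opposite to theirs. Theorem \ref{thm:main} reduces that case to the following question.

\begin{question}\label{q:open}
Does every purely loxodromic convergence action of $\pi_1(S)$ on $S^2$ have a Cannon--Thurston map?
\end{question}

On general compacta the answer is negative, by Baker--Riley \cite{BR} and Matsuda--Oguni \cite{MO}.

\section{The shape of the proof}\label{sec:shape}

From now on, \textbf{$G$ acts on $M=S^2$ as a purely loxodromic convergence group}. We use the basic theory of convergence groups \cite{Tuk94} and of laminations and currents \cite{Thu,Bon}. Our starting point is the following.

\begin{theorem}[{\cite[Theorem 1.2]{DZ}}]\label{thm:DZ}
There is a geodesic hyperbolic space $(X,d)$ with a proper isometric action of $G$ and an equivariant homeomorphism $M\cong\partial X$.
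\end{theorem}

Fix $o\in X$, and $\delta>0$ such that Gromov products satisfy $(a|c)_p\geq\min\{(a|b)_p,(b|c)_p\}-\delta$ for all $a,b,c\in X\cup M$. Although $X$ need not be locally compact, every sequence of distinct elements of $G$ has a subsequence with $g_no\to a\in M$ and $g_n^{-1}o\to b\in M$, and then $g_n\to a$ locally uniformly on $M\setminus\{b\}$. In particular, being pinched does not depend on the choice of $X$. Nontrivial elements of $G$ are loxodromic isometries of $X$, so axes in $\HH$ are not pinched.

Fix $y_0\in\HH$ and an equivariant Borel map $\iota\colon\HH\to Go$ sending a bounded fundamental domain containing $y_0$ to $o$. It is coarsely Lipschitz and uniformly proper. Inside distances $d$, Gromov products and limits in $M$, we write $y$ for $\iota(y)$. Given a smooth equivariant partition of unity $(\varphi_g)_{g\in G}$ on $\HH$ with compact supports, the function
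\[
\hat d(y,y')=\sum_{g,h}\varphi_g(y)\varphi_h(y')\,d(go,ho)
\]
is smooth and invariant, satisfies the triangle inequality, and differs from $d$ by a bounded amount.

The usual chain construction gives $\eps>0$ and an equivariant family of metrics $d_p$ on $X\cup M$, for $p\in X$, with $d_p(a,b)$ uniformly comparable to $e^{-\eps(a|b)_p}$ when $a\neq b$. Finally, for each $D$ there is $N_D$ such that
\begin{equation}\label{eq:count}
\#\{p\in Go:\ (x|z)_p\leq D,\ k\leq d(x,p)\leq k+1\}\leq N_D
\end{equation}
for all $x\in X$, $z\in X\cup M$ and $k\geq0$. Indeed, this set has diameter bounded in terms of $D$, and the action is proper.

For a geodesic $\ell\subset\HH$, put
\[
A_D(\ell)=\{y\in\HH:\ (x|x')_y\leq D\text{ for some }x,x'\in\ell\}.
\]
These are the points of $\HH$ that lie near the convex hull of $\iota(\ell)$ in $X$. We say that $\ell$ is \emph{regular} if each of its ends converges in $M$ and, for every $D$, the set $A_D(\ell)$ accumulates in $S^1=\partial\HH$ only at the endpoints of $\ell$. If $\ell$ is pinched, $z(\ell)\in M$ denotes the common limit of its ends. The \emph{crossing graph} of a set of geodesics joins two of them when they meet transversally.

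Theorem \ref{thm:lam} rests on three propositions, proved in Sections \ref{sec:ergodic}, \ref{sec:color} and \ref{sec:fill}. The first is a substitute for a Cannon--Thurston map.

\begin{proposition}\label{prop:ergodic}
For every geodesic current, almost every geodesic is regular. If there is no ending current, then $\iota$ is a quasi-isometric embedding.
\end{proposition}

The second is the only one that uses the topology of $S^2$. Its two colors play the role of the two ends of $S\times\mathbb{R}$. Calegari and Loukidou \cite{CL} obtain a similar decomposition for sphere-filling curves that send intervals to discs; here no curve is available.

\begin{proposition}\label{prop:color}
If $\ell_1,\dots,\ell_k$ are regular pinched geodesics and the points $z(\ell_i)$ are distinct, then their crossing graph is bipartite.
\end{proposition}

The third replaces the bounded diameter lemma for pleated surfaces.

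\begin{proposition}\label{prop:fill}
Let $H<G$ be finitely generated, and let $\mu\neq0$ be a compactly supported measured geodesic lamination on $\HH/H$ almost all of whose leaves are pinched. Then $H$ has finite index, and the support of $\mu$ is minimal and fills $\HH/H$.
\end{proposition}

To apply Proposition \ref{prop:color}, we need many distinct points $z(\ell)$.

\begin{lemma}\label{lem:atoms}
If $\ell$ is regular and pinched and $z(\ell)$ has nontrivial stabilizer, then $\ell$ is asymptotic to an axis. For an ending current and any $z\in M$, the set $\{\ell:z(\ell)=z\}$ is null.
\end{lemma}

\begin{proof}
Let $z(\ell)$ be the attracting point of $h$. The products $(o|z(\ell))_{h^no}$ are bounded for $n\geq0$, so the points $h^ny_0$ lie in some $A_D(\ell)$. Their limit in $S^1$ is therefore an endpoint of $\ell$.

A geodesic that is asymptotic to an axis, and is not that axis, is not recurrent in $S$. So the second claim follows from Proposition \ref{prop:ergodic} and Poincar\'e recurrence when $z$ has nontrivial stabilizer. Otherwise, the unit vectors tangent to $\{\ell:z(\ell)=z\}$ form a flow-invariant subset of $T^1\HH$ that injects into $T^1S$. Its measure is finite, hence zero.
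\end{proof}

\begin{lemma}\label{lem:connected}
Let $\cG\supset\cL$ be a $G$-invariant set of geodesics with bipartite crossing graph, and suppose that some member of $\cL$ crosses a member of $\cG$. Then the graph is connected, so the subgroup $G_0$ preserving both colors has index at most two. Each color class meets $\cL$ in the empty set or in a minimal filling lamination of $\HH/G_0$.
\end{lemma}

\begin{proof}
Let $\cC$ be the component of the graph containing such a member of $\cL$, let $H$ be its stabilizer, and let $K\neq\emptyset$ be the interior of its convex hull. The unions of the geodesics in two different components are disjoint connected sets, so their sets of endpoints are unlinked. Hence $gK\cap K=\emptyset$ for $g\notin H$, and $K/H$ embeds in $S$. Thus the convex core of $H$ has finite area, and $H$ is finitely generated. So is the subgroup $H_0<H$ preserving both color classes of $\cC$.

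Crossing is an open condition, so both classes are open in $\cG$. One of them, $\cC_0$, therefore has positive measure for some ending current $\mu$. As $g\cC_0\cap\cC_0=\emptyset$ for $g\notin H_0$, the restriction of $\mu$ to $\cC_0$ gives a finite flow-invariant measure on $T^1(\HH/H_0)$. By recurrence it is supported over the compact convex core. No two members of $\cC_0$ cross, so it is a measured lamination.

By Proposition \ref{prop:fill}, $H_0$ has finite index. Hence $K=\HH$, every geodesic crosses a member of $\cC$, and $\cC=\cG$. The same proposition shows that each color class meets the support of each ending current in the empty set or in a minimal filling lamination of $\HH/G_0$. Two such laminations that do not cross are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lam}]
If $\cL$ is empty, apply Proposition \ref{prop:ergodic}. If $\cL$ is nonempty and has no crossings, every ending current is a measured lamination of $S$. By Proposition \ref{prop:fill} their supports are minimal and filling, hence equal.

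Suppose that $\cL$ has a crossing. By Proposition \ref{prop:ergodic} and Lemma \ref{lem:atoms}, any finitely many members of $\cL$ can be approximated by regular pinched geodesics with distinct points $z(\ell)$. Close approximations keep all crossings. By Proposition \ref{prop:color} the crossing graph of $\cL$ has no odd cycle, and Lemma \ref{lem:connected} with $\cG=\cL$ gives (3).
\end{proof}

\section{Finding the Kleinian group}

We now deduce Theorems \ref{thm:main} and \ref{thm:domain}, using the following known results. Existence is due to Thurston and Ohshika \cite{Ohs}, uniqueness is the ending lamination theorem \cite{BCM}, and (2) is due to Mj \cite{Mj1,Mj2}.

\begin{theorem}\label{thm:kleinian}\leavevmode
\begin{enumerate}
\item Every minimal filling lamination of $S$ is the ending lamination of a singly degenerate representation $G\to\mathrm{PSL}_2(\mathbb{C})$ without parabolics, whose domain of discontinuity is an open disc. Every ordered pair of distinct such laminations is the pair of ending laminations of a doubly degenerate representation without parabolics. The latter has limit set $\Chat$ and is unique up to conjugacy.
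\item Every discrete faithful representation $\rho\colon G\to\mathrm{PSL}_2(\mathbb{C})$ without parabolics has a Cannon--Thurston map $\pi_\rho$. It identifies two distinct points of $S^1$ exactly when the geodesic joining them is a leaf of an ending lamination or a diagonal of one of its complementary ideal polygons.
\end{enumerate}
\end{theorem}

Recall that a geodesic which does not cross a minimal filling lamination is one of its leaves or diagonals. We will also use the following observation. Suppose that two convergence actions of $G$ on spheres are related by equivariant homeomorphisms $\Lambda\to\Lambda'$ and $\Omega\to\Omega'$, and that $\Omega/G$ is compact. Then the union of the two maps is a conjugacy. Indeed, if $k_n$ stays in a compact subset of $\Omega$, then $g_nk_n\to a\in\Lambda$ exactly when $a$ is the attracting point of $(g_n)$, and attracting points are determined by the action on $\Lambda$.

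\begin{proof}[Proof of Theorem \ref{thm:main}]
A Kleinian action has a Cannon--Thurston map by Theorem \ref{thm:kleinian}, applied to its orientation-preserving subgroup. Conversely, let $\pi\colon S^1\to\Lambda$ be a Cannon--Thurston map. We go through the cases of Theorem \ref{thm:lam}.

In case (1), $\pi$ is injective and $\Omega$ consists of two discs. Their common stabilizer $G_0$ has index at most two. The quotient of each disc by $G_0$ is a surface with fundamental group $G_0$, so each disc is $G_0$-equivariantly homeomorphic to $\HH$. By the observation above, the action is conjugate to the Fuchsian action on $\Chat$, with the elements of $G\setminus G_0$ composed with the reflection in the limit circle.

In cases (2) and (3), let $\cL'$ be the set of all pinched geodesics. These are the geodesics whose endpoints are identified by $\pi$. So $\cL'$ is closed, and contains the leaves and diagonals of the laminations that make up $\cL$. We claim that it contains nothing else. Suppose instead that $\ell'\in\cL'$ crosses each of these laminations.

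First, $\ell'$ is regular. If not, there are $y_n\in A_D(\ell')$ whose distance from $\ell'$ tends to infinity. Write $\iota(y_n)=g_no$. A subsequence of the geodesics $g_n^{-1}\ell'$ shrinks to a point $\zeta\in S^1$, so their images in $X$ converge uniformly to $\pi(\zeta)$. This contradicts $y_n\in A_D(\ell')$.

Next, $\cL'$ is closed and invariant and contains no axis, so $\ell'$ is not asymptotic to an axis. By Lemma \ref{lem:atoms}, the points $z(g\ell')$, $g\in G$, are distinct. Approximating members of $\cL$ as in the proof of Theorem \ref{thm:lam}, we see that $\cG=\cL\cup G\ell'$ has bipartite crossing graph.

In case (3) the crossing graph of $\cL$ is connected and its color classes are the two laminations. Since $\ell'$ crosses both, we have a contradiction. In case (2), Lemma \ref{lem:connected} shows that $\cL$ lies in one color class, so all translates of $\ell'$ lie in the other. But the closure of $G\ell'$ supports a current, which is ending, so this closure contains $\cL$. A translate of $\ell'$ close to a leaf that crosses $\ell'$ also crosses $\ell'$. This contradiction proves the claim.

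Let $\rho$ be the representation given by Theorem \ref{thm:kleinian} for these laminations, defined on $G$ in case (2) and on $G_0=\pi_1(S_0)$ in case (3). By the claim, $\pi$ and $\pi_\rho$ have the same fibers. They therefore induce an equivariant homeomorphism $\phi\colon\Lambda\to\Lambda(\rho)$.

In case (2), Alexander duality shows that $\Omega$, like $\Omega(\rho)$, is an open disc. Both are equivariantly homeomorphic to $\HH$, so $\phi$ extends to a conjugacy.

In case (3), $\Lambda$ is a sphere, so $\Lambda=M$ and $\phi$ conjugates $G_0$ to $\rho(G_0)$. Let $g\in G\setminus G_0$. The representation $\gamma\mapsto\rho(g\gamma g^{-1})$ has the same ordered pair of ending laminations as the mirror image of $\rho$. By uniqueness it equals $m\rho m^{-1}$ for an orientation-reversing M\"obius transformation $m$. Then $m$ and $\phi g\phi^{-1}$ agree on the attracting fixed points of $\rho(G_0)$, which are dense. So $\phi G\phi^{-1}$ is a M\"obius group.
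\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
Since $G$ is one-ended, $\Lambda$ is connected and $\Omega_0$ is a disc, with boundary $\Lambda$. Fix an equivariant homeomorphism $j\colon\HH\to\Omega_0$. For $a\in\Lambda$, we have $j(y_n)\to a$ if and only if $y_n\to a$.

A pinched geodesic $\ell$ gives a Jordan curve $J_\ell=j(\ell)\cup\{z(\ell)\}$, which separates the images of the two half-planes bounded by $\ell$. Hence crossing pinched geodesics have the same point $z(\ell)$, and Lemma \ref{lem:atoms} rules out case (3) of Theorem \ref{thm:lam}. In case (1) the action is conjugate to a Fuchsian one, as we saw above. So assume case (2), and let $\rho$ be singly degenerate with ending lamination $\cL$.

Let $Z\subset S^1\times\Lambda$ be the closed set of pairs $(\xi,a)$ for which some sequence in $\HH$ converges both to $\xi$ and to $a$. It projects onto each factor. Let $(\xi,a),(\eta,b)\in Z$, and suppose that $a$ and $b$ are equal, or lie on the boundary of one component $\Omega_1\neq\Omega_0$ of $\Omega$. We claim that $\pi_\rho(\xi)=\pi_\rho(\eta)$. Otherwise the geodesic from $\xi$ to $\eta$ crosses $\cL$, and by Lemma \ref{lem:atoms} it crosses a pinched leaf $\ell$ with $z(\ell)\notin\{a,b\}$. Then $J_\ell$ separates $a$ from $b$. This is absurd if $a=b$, and also if $\Omega_1\cup\{a,b\}$ is connected, since this set misses $J_\ell$.

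So we can define $\Phi(a)=\pi_\rho(\xi)$ for $(\xi,a)\in Z$, and extend $\Phi$ by a constant to each $\Omega_1$. On $\Omega_0$, let $\Phi$ be an equivariant homeomorphism onto $\Omega(\rho)$. The map is equivariant and onto. It is continuous on $\overline{\Omega}_0$ because $Z$ is closed and $\pi_\rho$ is a Cannon--Thurston map. If $a_n\to a\in\Lambda$ with $a_n$ in other components, a shortest arc from $a_n$ to $a$ contains a point of $\Lambda$ with the same image as $a_n$. So $\Phi$ is continuous everywhere.

Each slice $Z_\xi=\{a:(\xi,a)\in Z\}$ is a nested intersection of continua. If $\xi,\eta$ are the endpoints of a leaf of $\cL$, then $Z_\xi$ meets $Z_\eta$, since pinched leaves are dense and $Z$ is closed. By Theorem \ref{thm:kleinian}(2), the fiber of $\Phi$ over a point of $\Lambda(\rho)$ is therefore connected. Its complement is connected too: it consists of $\Omega_0$, some points of $\partial\Omega_0$, and the closures of some other components of $\Omega$.

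Let $p$ be conical for $\rho$. There are $g_n$ and $q\neq q'$ with $\rho(g_n)p\to q'$ and $\rho(g_n)\to q$ on $\Chat\setminus\{p\}$. Pass to a subsequence with $g_n\to a$ on $M\setminus\{b\}$. Then $\Phi(a)=q$, and a point $w\neq b$ of $\Phi^{-1}(p)$ would give $q'=\Phi(a)$. So $\Phi^{-1}(p)=\{b\}$.

Finally, if the action is Kleinian then $\Lambda$ is a continuous image of $S^1$, and so is locally connected. Conversely, assume that $\Lambda$ is locally connected, and let $\xi\in S^1$. Choose distinct lifts $\gamma_n$ of a filling closed geodesic that separate $y_0$ from $\xi$. In $X$ they are uniform quasi-geodesics leaving every bounded set, so the crosscuts $j(\gamma_n)$ have diameters tending to zero. By local connectivity, so do the regions that they cut off from $j(y_0)$; see \cite[\S2.2]{Pom}. Thus $\iota$ has a limit at every $\xi$. This gives a Cannon--Thurston map, and Theorem \ref{thm:main} applies.
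\end{proof}

\section{Following almost every geodesic}\label{sec:ergodic}

We measure how far a geodesic travels when it is viewed from each orbit point. Let $\ell$ be a parametrized geodesic, put $x_n=\iota(\ell(n))$, and fix $z\in X\cup M$. For $p\in Go$ and $\eta>0$, define
\[
v_\eta(n,p)=
\begin{cases}
d_p(x_n,x_{n+1})&\text{if }\max\{d_p(x_n,z),d_p(x_{n+1},z)\}\geq\eta,\\
0&\text{otherwise.}
\end{cases}
\]
If $v_\eta(n,p)\neq0$, then $(x_n|z)_p$ is bounded in terms of $\eta$. Also $v_\eta(n,p)$ is at most a constant times $e^{-\eps d(x_n,p)}$. So \eqref{eq:count} gives a constant $C_\eta$, independent of $\ell$, $z$ and $n$, with
\begin{equation}\label{eq:tail}
\sum_{p\,:\,d(x_n,p)\geq k}v_\eta(n,p)\leq C_\eta e^{-\eps k}\qquad(k\geq0).
\end{equation}
Walking from $x_m$ towards $x_n$ until the $d_p$-distance from $x_m$ first reaches $\eta$, we also see that
\begin{equation}\label{eq:walk}
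d_p(x_m,z)\geq2\eta\ \text{ and }\ d_p(x_m,x_n)\geq\eta
\quad\Longrightarrow\quad
\sum_{\min\{m,n\}\leq i<\max\{m,n\}}v_\eta(i,p)\geq\eta.
\end{equation}
In particular, the conclusion holds whenever $d_p(x_m,x_n)\geq4\eta$.

The first half of the next proof is an instance of the mass transport principle \cite{BLPS}.

\begin{proof}[Proof of Proposition \ref{prop:ergodic}]
View a current as a flow-invariant probability measure on $T^1S$. By averaging, lift it to a flow-invariant probability measure $\nu$ on the compact space $(T^1\HH\times M)/G$ of pairs $(\ell,z)$. Let $P_k$ be the set of points $go$ for which the nearest point of $\ell$ to $gy_0$ lies in $\ell([k,k+1))$, and put $w(n,k)=\sum_{p\in P_k}v_\eta(n,p)$. The time-one map shifts both indices, so
\[
\int\sum_n w(n,k)\,d\nu=\int\sum_{k'}w(0,k')\,d\nu\leq C_\eta .
\]
Hence, almost surely, for all $k$ and all rational $\eta>0$,
\begin{equation}\label{eq:finite}
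\sum_{p\in P_k}\sum_n v_\eta(n,p)<\infty .
\end{equation}

By \eqref{eq:walk} and \eqref{eq:finite} with $p=o$, the sequence $x_n$ is $d_o$-Cauchy as $n\to+\infty$ and as $n\to-\infty$. It leaves every bounded set, so both ends of $\ell$ converge in $M$. Now fix $D$. There is $\eta>0$ such that every $y\in A_D(\ell)$ either lies within a bounded distance of $\ell$, or satisfies $d_{\iota(y)}(x_m,x_n)\geq4\eta$ for some $m,n$. By \eqref{eq:walk} and \eqref{eq:finite}, each $P_k$ contains only finitely many points of $\iota(A_D(\ell))$. So $\ell$ is regular.

Suppose now that $\iota$ is not a quasi-isometric embedding. Then there are geodesic segments $\ell([0,T])$, with $T\to\infty$ through integers, for which $d(x_0,x_T)=o(T)$. Take $z=x_0$, and fix $\eta>0$ and an integer $K$. Let $t\in[K,T-K]$ be an integer with
\begin{equation}\label{eq:bad}
d_{x_t}(x_{t-K},x_{t+K})\geq4\eta .
\end{equation}
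One of $x_{t\pm K}$ is at $d_{x_t}$-distance at least $2\eta$ from $z$. By \eqref{eq:walk}, either $d_{x_t}(x_0,x_T)\geq\eta$, or
\[
\sum_{0\leq n<T,\ |n-t|\geq K}v_\eta(n,x_t)\geq\eta .
\]
The first alternative holds for $o(T)$ values of $t$, by \eqref{eq:count}. By \eqref{eq:tail} and uniform properness, the second holds for at most $\theta_\eta(K)T$ values, where $\theta_\eta(K)\to0$ as $K\to\infty$.

Let $\mu$ be a weak limit of the normalized length measures on these segments in $T^1S$. It is flow-invariant. Let $U(K,R)\subset T^1S$ be the set where $(x_{-K}|x_K)_{x_0}\leq R$. There is a constant $c$, independent of $K$ and $R$, such that $U(K,R+c)$ contains an open neighborhood of $U(K,R)$ together with its flow for times in $[-1,1]$. For a suitable $\eta=\eta(R)$ and all large $K$, the count of solutions to \eqref{eq:bad} therefore gives $\mu(U(K,R))\leq\theta_\eta(K)$. A geodesic whose ends have distinct limits lies in $U(K,R)$ for some $R$ and all $K$. So $\mu$-almost every geodesic is pinched, and forgetting orientations gives an ending current.
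\end{proof}

\section{Coloring the pinched geodesics}\label{sec:color}

Draw a large circle in $\HH$, and complete each pinched geodesic outside the circle to a chord through $z(\ell)$. If this graph embedded in $M$, the two sides of the circle would give the coloring. We will find a map to $M$ that is close enough to an embedding.

All chains in this section have coefficients in $\mathbb{Z}/2$. For a $1$-cycle $T$ in the plane and a $0$-chain $v$ off it, let $w(T,v)$ be the sum of the winding numbers of $T$ about the points of $v$. In general position, $w(T,\partial b)$ is the intersection number $T\cdot b$. The next lemma is the planar topological Radon theorem \cite{BB}, in a form for chains like that of \cite{GPPTW}. We include the standard proof.

\begin{lemma}\label{lem:radon}
Let $v_1,\dots,v_4$ be $0$-chains in the plane, each with an odd number of points, and let $e_{ij}$ be piecewise linear $1$-chains with $\partial e_{ij}=v_i+v_j$. Assume that chains with no index in common are in general position. Let $T_i$ be the sum of the three $e_{jk}$ with $i\notin\{j,k\}$. Then
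\[
\sum_{i=1}^4w(T_i,v_i)+e_{12}\cdot e_{34}+e_{13}\cdot e_{24}+e_{14}\cdot e_{23}=1 .
\]
\end{lemma}

\begin{proof}
Adding a cycle $T$ to $e_{12}$ changes the left side by $w(T,v_3+v_4)+T\cdot e_{34}=0$. Adding $\partial b$ to $v_1$ and $b$ to each $e_{1j}$ changes it by $w(T_1,\partial b)+b\cdot T_1=0$. Such moves, with the indices permuted, reduce us to a convex quadrilateral with its diagonals, where the value is $1$.
\end{proof}

The map to $M$ will be a continuous version of radial projection from $o$.

\begin{lemma}\label{lem:radial}
There is a continuous map $u\colon\HH\to M$ for which $(o|u(y))_y$ is bounded.
\end{lemma}

\begin{proof}
Some $a\in M$ is not conical. Otherwise the action would be uniform \cite{Tuk98} and $\partial G$ would be $S^2$ \cite{Bow}. For this point, $(o|a)_y\to\infty$ as $y$ leaves the compact sets of $\HH$. Indeed, if $(g_n^{-1}o|g_n^{-1}a)_o$ were bounded along a sequence of distinct elements, then $g_no\to a$, and a subsequence of $g_n^{-1}$ would exhibit $a$ as conical.

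Consider the bundle over the compact manifold $(\HH\times M)/G$ whose fiber over $(y,b)$ is $M\setminus\{b\}$. Its fibers are contractible, so it has a section. This is a continuous equivariant map $c\colon\HH\times M\to M$ with $c(y,b)\neq b$. By compactness $(b|c(y,b))_y\leq D$ for some $D$. Put $u(y)=c(y,a)$. Outside a compact set we have $(o|a)_y>D+\delta$, and hence $(o|u(y))_y\leq D+\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:color}]
Let $r(y)=\hat d(y_0,y)$, a smooth proper function. By Lemma \ref{lem:radial}, $(y|u(y))_o\geq r(y)-O(1)$. In particular, $y_n\to z\in M$ implies $u(y_n)\to z$. Let $R$ be a large regular value of $r$ and of its restrictions to the $\ell_i$, and put $C=r^{-1}(R)$. This is a compact $1$-manifold, possibly disconnected.

For $\ell=\ell_i$, the set $\ell\cap\{r\geq R\}$ consists of finitely many segments and two rays. Join the rays at a point at infinity, and extend $u$ to that point by $z(\ell)$. The image is a $1$-chain $e(\ell)$ with boundary $u(\ell\cap C)$. For any fixed sets $P,Q\subset\HH$, the following hold once $R$ is large.
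\begin{enumerate}[label=(\alph*)]
\item If $P$ and $Q$ have no common accumulation point in $S^1$, then $u(P\cap C)$ misses $u(Q\cap C)$.
\item If $P$ does not accumulate at an endpoint of $\ell$, then $u(P\cap C)$ misses $e(\ell)$.
\item The chains $e(\ell_i)$ have disjoint images.
\end{enumerate}
To see this, suppose that $u(x)=u(y)$ with $r(x)\geq r(y)=R$. Then $(x|y)_o\geq R-O(1)$, so $(o|x)_y=O(1)$. If also $r(x)=R$, then $x$ and $y$ are boundedly close in $X$, hence in $\HH$. This gives (a). If instead $x\in\ell$, then $y\in A_D(\ell)$ with $D$ independent of $R$, and the same is true if $u(y)=z(\ell)$. So regularity gives (b). Finally, $e(\ell_i)$ shrinks to $z(\ell_i)$ as $R\to\infty$, which gives (c).

We use only finitely many instances of (a)--(c). Fix $R$ so that they all hold, and so that $r<R$ on a ball containing all the crossing points. Perturb $u$ on the finite graph formed by $C$ and the chords, making it piecewise linear and generic while keeping these disjointness properties. Delete from $M$ a point outside its image, so that winding numbers are defined.

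Suppose that $\ell=\ell_i$ is crossed by $\ell'=\ell_j$. Let $H_+$ and $H_-$ be the closed half-planes bounded by $\ell$. Form the cycles and $0$-chains
\[
T_\pm=e(\ell)+u(H_\pm\cap C),\qquad v_\pm=u(\ell'\cap H_\pm\cap C).
\]
By (a) and (b), $v_\mp$ misses $T_\pm$. Define
\[
s(\ell)=w(T_+,v_-)+w(T_-,v_+)\in\mathbb{Z}/2 .
\]
This does not depend on $\ell'$. Indeed, given a second choice $\ell''$, let $P\subset H_+$ be the region between $\ell'$ and $\ell''$. The two versions of $v_+$ differ by the boundary of $u(P\cap C)$, and this chain misses $T_-$ by (a) and (b). The same argument applies to $v_-$.

Now number the four rays of $\ell\cup\ell'$ at their crossing point in cyclic order, with the first and third in $\ell$. Each ray meets $C$ an odd number of times; let $v_1,\dots,v_4$ be the images of these intersections. Put $e_{13}=e(\ell)$ and $e_{24}=e(\ell')$. Let $e_{12},e_{23},e_{34},e_{14}$ be the images of the parts of $C$ in the four quadrants. By (a) and (c), the three intersection numbers in Lemma \ref{lem:radon} vanish. What remains of that lemma is $s(\ell)+s(\ell')=1$. So $s$ is a proper two-coloring of the non-isolated vertices.
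\end{proof}

\section{Ruling out laminations that do not fill}\label{sec:fill}

Let $H<G$, and let $\mu$ be a finite flow-invariant measure with compact support in $T^1(\HH/H)$. Its \emph{length in $X$} is
\[
L(\mu)=\lim_{n\to\infty}\frac1n\int\hat d(\ell(0),\ell(n))\,d\mu .
\]
By subadditivity the limit is an infimum, so $L$ is upper semicontinuous on measures supported in a fixed compact set. For the length measure on a closed geodesic $\alpha$, it is the stable translation length $L(\alpha)$ on $X$.

\begin{lemma}\label{lem:zero}
If $\mu$-almost every geodesic is pinched, then $L(\mu)=0$.
\end{lemma}

\begin{proof}
Keep the notation $x_n=\iota(\ell(n))$, and write $z=z(\ell)$. By Kingman's theorem, $d(x_0,x_n)/n$ and $d(x_0,x_{-n})/n$ converge almost everywhere to the same invariant function $a$, whose integral is $L(\mu)$. If $L(\mu)>0$, restrict $\mu$ to the set where $a>0$. Then $(x_k|x_{k+1})_{x_0}=ak+o(k)$. Summing the distances $d_{x_0}(x_k,x_{k+1})$ over $k\geq n$ gives $(x_n|z)_{x_0}\geq an-o(n)$, and hence $(x_0|z)_{x_n}=o(n)$. The backward end also converges to $z$, so the same estimate gives $(x_{-n}|z)_{x_0}\geq an-o(n)$. But $(x_0|z)_{x_n}$ and $(x_{-n}|z)_{x_0}$ have the same distribution, a contradiction.
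\end{proof}

Now let $H<G$ be a non-cyclic finitely generated subgroup of infinite index. Its convex core $Y=\widetilde Y/H$ is a compact surface with nonempty geodesic boundary. Mark one point on each boundary component, and consider the topological triangulations $\tau$ of $Y$ with these vertices. They all have the same number $N$ of triangles. The lifted triangulation of $\widetilde Y$ is dual to a tree, and $|h|_\tau$ denotes the translation length of $h\in H$ on this tree. Let $\|\tau\|$ be the sum, over the edges of $\tau$, of the distance in $X$ between the endpoints of a lift.

The next lemma is the main estimate of this section. Its proof adapts Kneser's count of non-parallel normal pieces. For related estimates on the one-holed torus and the four-holed sphere, see \cite{BowM,Sch1,Sch2}.

\begin{lemma}\label{lem:trunk}
There are a constant $C$ and a finite set $\mathcal{B}$ of nontrivial non-peripheral elements of $H$ such that every $\tau$ satisfies
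\[
\min_{\beta\in\mathcal{B}}|\beta|_\tau\leq C(1+\|\tau\|).
\]
\end{lemma}

\begin{proof}
Define the \emph{depth} of a lifted edge with endpoints $x,y$ to be $(x|y)_o$. By \eqref{eq:count}, for each $D$ the number of edges of depth at most $D$ is $O(1+\|\tau\|)$. All constants below are independent of $\tau$.

\smallskip\noindent\emph{A shallow edge.}
Let $\gamma$ generate the stabilizer of a boundary line $\partial_0$ of $\widetilde Y$. Turning around a vertex shows that $\gamma$ moves each triangle with an edge in $\partial_0$ by at most $3N$ in the dual tree. The triangles along the axis of $\gamma$ form a strip bounded by two $\gamma$-invariant edge paths, each with at most $3N$ edges per period. Let $P$ be the path on the side away from $\partial_0$.

Since $\gamma$ is loxodromic on $X$, there are $n$ and $D'$ such that each $w\in X$ satisfies $(\gamma^jw|\gamma^{j+n}w)_o\leq D'$ for some $j$. (Choose $j$ so that the two points project to the quasi-axis on opposite sides of $o$.) Apply this to a vertex of $P$. Then some edge $e_0$ of $P$ has depth at most $D_0=D'+3Nn\delta$. Let $\Delta_0$ be the triangle of the strip with side $e_0$. Put
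\[
E=18N+8,\qquad D=D_0+5\delta(E+1),\qquad B=10(D+\delta).
\]

\smallskip\noindent\emph{A path of shallow edges.}
Walk from $e_0$ away from the strip. Stop at $e_i$ if it lies in $\partial\widetilde Y$ or has depth greater than $D-\delta$. Otherwise, by hyperbolicity, the next triangle has another side $e_{i+1}$ whose depth exceeds that of $e_i$ by at most $\delta$. This produces distinct edges $e_0,\dots,e_m$ of depth at most $D$, so $m=O(1+\|\tau\|)$. We will show that one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item The edge $e_m$ lies in $\partial\widetilde Y$.
\item Some $h\in H\setminus\{1\}$ with $d(o,ho)\leq B$ takes one of the $e_i$ to another.
\end{enumerate}

This suffices. In case (i), $e_m$ belongs to a finite set independent of $\tau$, since boundary edges have bounded length in $X$. It does not lie in $\partial_0$; let $h$ generate the stabilizer of its boundary line. In case (ii), $h\notin\langle\gamma\rangle$, because the region beyond $e_0$ shares no edge with its translates under nontrivial powers of $\gamma$. In either case, $h$ lies in a fixed finite subset of $H\setminus\langle\gamma\rangle$ and moves $\Delta_0$ by at most $2m+3N$. The group $\langle\gamma,h\rangle$ is not cyclic, so it contains elements with crossing axes, which are non-peripheral. Choose one such element $\beta$ for each $h$. It is a fixed word in $\gamma$ and $h$, so $|\beta|_\tau=O(1+m)$, as required.

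\smallskip\noindent\emph{Ordering the translates of the path.}
Assume that (i) and (ii) fail, so that $e_m$ has depth greater than $D-\delta$. A \emph{sheet} over an edge $e=(x,y)$ is a pair $(j,h)$ with $he_j=e$, and its \emph{center} is $ho$. Centers $p,p'$ of distinct sheets over $e$ satisfy $(x|y)_p,(x|y)_{p'}\leq D$ and $d(p,p')>B$. Since $(p|y)_x\geq d(x,p)-D$, and likewise for $p'$, hyperbolicity gives
\[
|d(x,p)-d(x,p')|\geq d(p,p')-2(D+\delta)>8(D+\delta).
\]
So distance from $x$ orders the sheets over $e$, and distance from $y$ gives the reverse order. If $p$ is nearer to $x$ than $p'$ is, then
\begin{equation}\label{eq:neighbor}
(x|p)_{p'}\geq d(p,p')/2>B/2 .
\end{equation}

A sheet $(j,h)$ with $0<j<m$ continues through both triangles at $e$, to the sheets $(j\pm1,h)$. Let $(x,y,w)$ be one of these triangles. If a sheet with center $p$ continues to $(x,w)$, then $d(x,p)\leq(y|w)_x+D+\delta$. If it continues to $(w,y)$, then $d(x,p)\geq(y|w)_x-D-\delta$. So all sheets of the first kind precede all sheets of the second. In particular, at most one pair of consecutive sheets over $e$ \emph{splits} in this triangle, in the sense of continuing to different sides.

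\smallskip\noindent\emph{Counting changes of neighbor.}
Each index $j$ gives one $H$-orbit of sheets. Call $j$ \emph{special} if $(j,1)$ is first or last over $e_j$, or is consecutive with a sheet of index $0$ or $m$. At most $6N+4$ indices are special. Call the step from $e_i$ to $e_{i+1}$ \emph{exceptional} if $i$ or $i+1$ is special, or if $(i,1)$ or $(i+1,1)$ belongs to a pair that splits in the triangle between these edges. Modulo $H$ there are at most $3N$ splittings, each accounting for at most two steps. So at most $E$ steps are exceptional.

Write $e_i=(x_i,y_i)$, with $x_i$ on the left of the walk. Across a non-exceptional step, both neighbors of our sheet continue alongside it, in both directions. The sheets over both edges are ordered by distance from the common vertex. Hence the centers $p$ and $q$ of its left and right neighbors do not change.

Along a run of non-exceptional steps, \eqref{eq:neighbor} gives $(x_i|p)_o>B/2$ and $(y_i|q)_o>B/2$, with $p$ and $q$ fixed. As $(x_i|y_i)_o\leq D<B/2-2\delta$, hyperbolicity shows that $(x_i|y_i)_o$ is within $2\delta$ of $(p|q)_o$. So the depth rises by at most $4\delta$ along a whole run, and by at most $\delta$ at an exceptional step. The depth of $e_m$ is then at most
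\[
D_0+\delta E+4\delta(E+1)=D-\delta ,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fill}]
It is enough to show that a minimal component of $\mu$ fills a closed surface, so assume that $\mu$ has minimal support. The support is not a closed geodesic, since axes are not pinched. Suppose that the subsurface it fills has boundary. Replace $H$ by the fundamental group of that subsurface, and let $Y$ be its convex core. Then $i(\mu,\beta)>0$ for every nontrivial non-peripheral $\beta\in H$.

Fix a triangulation $\tau$ and an essential non-peripheral simple closed curve $\alpha\subset Y$, with Dehn twist $T$. The curve $\alpha$ crosses the edges of $\tau$ a total of $|\alpha|_\tau$ times, and $T^n$ inserts $\alpha^{\pm n}$ at each crossing. So
\[
\|T^n\tau\|\leq n|\alpha|_\tau L(\alpha)+o(n).
\]
Similarly, $T^{-n}$ inserts $i(\alpha,\beta)$ such powers into $\beta$. The cancellation between them in the dual tree is bounded independently of $n$, because distinct lifts of $\alpha$ have bounded overlap. So
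\[
|\beta|_{T^n\tau}=|T^{-n}\beta|_\tau=n|\alpha|_\tau\,i(\alpha,\beta)+o(n).
\]
Applying Lemma \ref{lem:trunk} to $T^n\tau$ and letting $n\to\infty$, we obtain
\[
\min_{\beta\in\mathcal{B}}i(\alpha,\beta)\leq C\,L(\alpha).
\]
Weighted simple closed curves are dense among the measured laminations in the interior of $Y$. The left side is continuous and $L$ is upper semicontinuous, so
\[
0<\min_{\beta\in\mathcal{B}}i(\mu,\beta)\leq C\,L(\mu).
\]
This contradicts Lemma \ref{lem:zero}.
\end{proof}

\end{document}
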